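\documentclass[11pt]{amsart}
\usepackage{fullpage, amsmath, amssymb}

\title{Ergodic integrals of area-preserving flows with arbitrary analytic saddles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{question}[equation]{Question}
\newtheorem{remark}[equation]{Remark}

\newcommand{\bR}{\mathbf{R}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{abstract}
We determine the deviation spectrum of almost every area-preserving flow on a closed surface whose fixed points are isolated and analytic. For all smooth observables, this was previously known only when the saddles are perfect, i.e., have Hamiltonian $\operatorname{Im}(x+iy)^m$.

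The growth exponent of the ergodic integrals of a smooth function is either a Kontsevich--Zorich exponent or one minus a real integrability threshold. When the saddles have finite Milnor number and real branches, the positive exponents of the second kind are the numbers $1-\alpha$, where $\alpha<1$ runs over the Hodge spectra of the saddles. The number of positive exponents is then the genus of the surface plus the genera of the Milnor fibers.

For minimal flows we also solve the cohomological equation. We find all obstructions to a continuous solution, and prove that invariant distributions are the only obstructions to a smooth one.
\end{abstract}
\maketitle

\section{Introduction}\label{s:intro}
We compute the rate of growth of the ergodic integrals of a typical area-preserving flow on a surface, allowing the fixed points to be arbitrary isolated analytic singularities. The problem goes back to Zorich \cite{Zo97} and Kontsevich \cite{Ko}, and had been solved for perfect saddles (see Remark \ref{r:hist}). The answer has a global part, of dimension equal to the genus, and a local part at each fixed point, which can be read from a resolution of the singularity. The obstructions to solving the cohomological equation in continuous functions split in the same way.

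We first give the results in a case where the local parts are classical invariants of plane curves. The general statements are in \S\ref{s:gen}, and \S\ref{ss:outline} outlines their proof. The proofs are in \S\ref{s:pf} and \S\ref{s:smooth}.

\subsection{Minimal flows with totally real saddles}
Let $M$ be a closed connected smooth surface with a smooth area form $\omega$. Let $X$ be a smooth vector field preserving $\omega$, with flow $\phi_t$, whose zero set $\Sigma$ is finite and nonempty. The form $\eta:=i_X\omega$ is closed, so near $\sigma\in\Sigma$ we can write $\eta=dH_\sigma$ with $H_\sigma(\sigma)=0$. Throughout the paper we assume:
\begin{equation}\label{e:an}
\text{each germ $H_\sigma$ is real analytic in some smooth chart.}
\end{equation}
This holds for every real analytic flow. By finite determinacy, it also holds whenever the germs $H_\sigma$ have finite Milnor number.

In \S\ref{ss:transv} we define a Lebesgue null set $\cN\subseteq H^1(M,\Sigma;\bR)$ depending only on $(M,\Sigma)$. We call the flow \emph{typical} if $[\eta]\notin\cN$. This is Katok's notion of almost every flow \cite{Ka}. It does not restrict the singularities, since $[\eta]$ can be moved in any direction by adding a small closed form vanishing near $\Sigma$.

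A \emph{saddle connection} is a nonconstant orbit which converges to $\Sigma$ in both directions. The flow is \emph{minimal} if it has none, and every half-orbit which does not converge to $\Sigma$ is dense. A typical minimal flow on a surface of genus $g$ has Kontsevich--Zorich exponents $1=\nu_1>\cdots>\nu_g>0$, recalled in \S\ref{s:rec}.

For $f\in C^\infty(M)$, put
\[
\cI_f(x,t):=1+\max_{0\le t'\le t}\Bigl|\int_0^{t'}f(\phi_rx)\,dr\Bigr|.
\]
We say that $f$ has \emph{exponent} $\nu(f)$ if $\log\cI_f(x,t)/\log t\to\nu(f)$ as $t\to\infty$, for almost every $x$.

Call $\sigma$ \emph{totally real} if $H_\sigma$ has finite Milnor number $\mu_\sigma$ and every branch of the complex curve $H_\sigma=0$ is invariant under conjugation. Let $\Sp(H_\sigma)$ be the Hodge spectrum. We normalize it to consist of $\mu_\sigma$ rational numbers in $(0,2)$, counted with multiplicity \cite{AGV}.

\begin{theorem}\label{t:spec}
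Suppose the flow is typical and minimal, and its fixed points are totally real. Then every $f\in C^\infty(M)$ has an exponent $\nu(f)\in[0,1]$. For $a>0$, the dimension of $\{f:\nu(f)\le a\}/\{f:\nu(f)<a\}$ is the number of times that $a$ occurs in the list
\[
\nu_1,\ldots,\nu_g;\qquad 1-\alpha\quad(\sigma\in\Sigma,\ \alpha\in\Sp(H_\sigma),\ \alpha<1).
\]
\end{theorem}

For instance, the germ $y^2-x^3$ contributes the exponent $\frac16$, the germ $y^2-x^4$ contributes $\frac14$, and $y^3-x^4$ contributes $\frac5{12},\frac16,\frac1{12}$.

\begin{remark}\label{r:hist}
The exponents $\nu_i$ were obtained by Forni \cite{Fo02} for functions vanishing to high enough order on $\Sigma$, and his result was refined by Bufetov \cite{Buf}. All smooth functions were treated by Fr\k{a}czek and Ulcigrai \cite{FU} for nondegenerate saddles, and by Fr\k{a}czek and Kim \cite{FK1} for the perfect saddles $H_\sigma=\operatorname{Im}(x+iy)^m$. The spectral numbers less than $1$ of a perfect saddle are $(k+2)/m$, with multiplicity $k+1$, for $0\le k<m-2$. So Theorem \ref{t:spec} recovers the exponents $(m-2-k)/m$ of \cite{FK1}.

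Perfect saddles are quite special, and none of the three germs above is perfect. Berk, Fr\k{a}czek and Trujillo \cite{BFT} construct a family of imperfect saddles for which they prove ergodicity of certain extensions. Kanigowski, Okunev and Zelada \cite{KOZ} study weak mixing for general analytic saddles, and note that such saddles had not been studied systematically.
\end{remark}

\subsubsection{Restatement in terms of Milnor fibers}
Let $b_\sigma$ be the number of branches of $H_\sigma=0$ and $g_\sigma$ the genus of its Milnor fiber, so that $\mu_\sigma=2g_\sigma+b_\sigma-1$. The spectrum is symmetric about $1$ and contains $1$ with multiplicity $b_\sigma-1$. Hence exactly $g_\sigma$ spectral numbers are less than $1$.

\begin{corollary}
Under the hypotheses of Theorem \ref{t:spec}, the functions of exponent zero form a subspace of $C^\infty(M)$ of codimension $g+\sum_\sigma g_\sigma$.
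\end{corollary}

\subsection{The cohomological equation}
For a continuous function $u$, the equation $Xu=f$ means that $u(\phi_tx)-u(x)=\int_0^tf(\phi_rx)\,dr$ for all $x$ and $t$. Let $\delta_\sigma=g_\sigma+b_\sigma-1$ be the delta invariant of the curve $H_\sigma=0$.

\begin{theorem}\label{t:delta}
Under the hypotheses of Theorem \ref{t:spec}, the functions $f\in C^\infty(M)$ for which $Xu=f$ has a solution $u\in C^0(M)$ form a closed subspace of codimension $g+\sum_\sigma\delta_\sigma$.
\end{theorem}

The next result needs no hypothesis on the fixed points beyond \eqref{e:an}.

\begin{theorem}\label{t:smooth}
For a typical minimal flow, $X:C^\infty(M)\to C^\infty(M)$ has closed image. Equivalently, $Xu=f$ has a smooth solution if and only if every invariant distribution annihilates $f$.
\end{theorem}

\begin{remark}
The equation was first solved by Forni \cite{Fo97}, in weighted Sobolev spaces, and then by Marmi, Moussa and Yoccoz \cite{MMY05} for interval exchanges. For perfect saddles, Fr\k{a}czek and Kim \cite{FK2} found the obstructions to solving it on the whole H\"older scale. We do not extend their H\"older results, nor the $L^1$ estimates of \cite{FK1}.
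\end{remark}

\section{General analytic saddles, minimal components, and invariant distributions}\label{s:gen}
We now assume only \eqref{e:an}. Thus the branches need not be real, the Milnor numbers may be infinite, and the flow need not be minimal.

\subsection{The local exponent}\label{ss:locexp}
Remove from $M$ the set $\Sigma$ and the finitely many saddle connections. By Maier's theorem (see \cite[\S14.6]{KH} or \cite[Theorem 3.1.7]{NZ}), each component of what remains is of one of two kinds. Either it consists of periodic orbits, or every half-orbit in it which does not converge to $\Sigma$ is dense in it. We fix a component $M'$ of the second kind, called a \emph{minimal component}, and let $g$ denote its genus.

Let $U_\sigma$ be a small closed disc about $\sigma$ in the analytic chart. Unless $\sigma$ is an extremum, $H_\sigma^{-1}(0)$ consists of $\sigma$ and finitely many half-branches, alternately incoming and outgoing. These cut $U_\sigma$ into \emph{sectors}, each of which lies in $M'$ or is disjoint from it. For a sector $S$ and small $s>0$, the set $S_s:=S\cap\{|H_\sigma|=s\}$ is a single orbit arc. We write $S_0$ for the union of the two half-branches bounding $S$.

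Choose a composition $\pi$ of blow-ups of real points, beginning with $\sigma$, such that $H_\sigma\circ\pi$ has normal crossings at all real points. For an exceptional curve $E$, let $N_E$ be the order of $H_\sigma\circ\pi$ along $E$, and let $A_E-1$ be that of $\pi^*\omega$. For $f\in C^\infty(M)$, let $v_E(f)\le\infty$ be the order of $f\circ\pi$ along $E$. It depends only on the Taylor series of $f$ at $\sigma$. Say that $E$ \emph{borders} $M'$ if an arc of $E$ lies in the closure of $\pi^{-1}(M')$.

\begin{definition}
With $E$ running over the exceptional curves, at all fixed points, which border $M'$, set
\[
\alpha(f):=\min_E\frac{v_E(f)+A_E}{N_E}\in(0,\infty],\qquad a(f):=\max(0,1-\alpha(f))\in[0,1).
\]
\end{definition}

Computing in the charts of the resolution, one sees that $1-a(f)$ is the supremum of the $\alpha\le1$ for which $f\,|H_\sigma|^{-\alpha}$ is integrable on $M'\cap U_\sigma$ for all $\sigma$.

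\subsection{The general results}
\begin{theorem}\label{t:dev}
Let $M'$ be a minimal component of a typical flow. There are invariant distributions $D_1,\ldots,D_g$ on $M$, linearly independent on $C_c^\infty(M')$ and with $D_1(f)=\int_{M'}f\omega$, such that the following holds. For almost every $x\in M'$ and every $f\in C^\infty(M)$,
\begin{equation}\label{e:dev}
\lim_{t\to\infty}\frac{\log\cI_f(x,t)}{\log t}=\max\bigl(\{a(f)\}\cup\{\nu_i:D_i(f)\ne0\}\bigr).
\end{equation}
\end{theorem}

\begin{theorem}\label{t:cont}
Let the flow be typical and minimal, and let $f\in C^\infty(M)$. Then $Xu=f$ has a solution $u\in C^0(M)$ if and only if $\alpha(f)>1$ and $D_1(f)=\cdots=D_g(f)=0$.
\end{theorem}

\begin{example}
The germ $x((x^2+y^2)^2+y^5)$ has one real branch and two conjugate cusps, and $g_\sigma=8$. A single blow-up gives normal crossings at the real points, with $N_E=5$ and $A_E=2$. So the germ contributes the exponents $\frac35,\frac25,\frac15$ with multiplicities $1,2,3$, only six in all. Thus Theorem \ref{t:spec} fails without the hypothesis on the branches.
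\end{example}

\begin{example}
The number $a(f)$ cannot be read from the integrals over complete passages through the sectors. Take $H_\sigma=y^3-x^4$, $\omega=dx\wedge dy$ and $f=x$ near $\sigma$. By symmetry, the integral of $f$ over every $S_s$ is zero. Nevertheless $\sigma$ contributes $\frac16$ to $a(f)$, because the integral over half of $S_s$ has size $s^{-1/6}$.
\end{example}

\begin{question}
Does \eqref{e:dev} hold, with $a(f)$ defined by integrability, if \eqref{e:an} is replaced by the assumption that no $H_\sigma$ has zero Taylor series?
\end{question}

\subsection{Outline of the proof}\label{ss:outline}
The steps below are carried out in the correspondingly numbered subsections of \S\ref{s:pf}.
\begin{enumerate}
\item We choose a transversal whose return map is an interval exchange $T$, with lengths given by independent periods of $\eta$.
\item We estimate the integrals of $f$ over $S_s$ and its subarcs on the resolution. This is the classical method for the asymptotics of integrals \cite{AGV}.
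\item We deduce bounds on the integral $\varphi_f$ of $f$ up to the first return, and on its derivatives. No asymptotic expansion of $\varphi_f$ is needed.
\item We compare $\varphi_f$ under renormalization with a step function, whose coordinates define the $D_i$. Correction by step functions is due to Marmi, Moussa and Yoccoz \cite{MMY05}, and was extended to singular functions in \cite{FU,FK1}. We prove the version we need by truncation.
\item We prove Theorem \ref{t:dev}. As in \cite{FK1}, the lower bound $a(f)$ comes from close approaches to a saddle. We apply this to a subarc on which $f$ has constant sign, so that nothing can cancel.
\item We apply step (4) to $\varphi_f'$ and use the boundary operator of \cite{MMY12} to prove Theorem \ref{t:cont}.
\item For totally real saddles, the local conditions define multiplier and adjoint ideals. This gives Theorems \ref{t:spec} and \ref{t:delta}.
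\end{enumerate}

\section{Recollections on interval exchanges}\label{s:rec}
A general reference is \cite{Yo}. Let $T:I\to I$ exchange open intervals $I_1,\ldots,I_d$ according to an irreducible permutation, $d\ge2$. Let $\cH\subseteq\bR^d$ be the image of the antisymmetric (intersection) matrix of the permutation, and $2g$ its dimension. We identify $\bR^d$ with the functions which are constant on each $I_j$.

For almost all lengths, $T$ has no connection, and Zorich's induction yields intervals $I=I^{(0)}\supset I^{(1)}\supset\cdots$. The return map to $I^{(k)}$ exchanges $d$ intervals $I^{(k)}_j$. The iterates of $I^{(k)}_j$ before its return are the floors of a \emph{tower of level $k$}. The floors of the $d$ towers partition $I$ up to a finite set, and each lies in one of $I_1,\ldots,I_d$. A \emph{passage} is an orbit segment going from the bottom of a tower to its top.

Let $(Z_k)_{ij}$ be the number of passages through the $j$th tower of level $k$ in a passage through the $i$th tower of level $k+1$. Then $Q_k:=Z_{k-1}\cdots Z_0$ lies in $GL_d(\bZ)$. Write $\|Z\|$ for the sum of the entries of $Z$. For almost all lengths, the following hold.
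\begin{itemize}
\item[(Z1)] The averages $\frac1k\sum_{i<k}\log\|Z_i\|$ converge to a finite limit.
\item[(Z2)] For each $k$ there is $k'>k$, with $k'=k+o(k)$, such that $Z_{k'-1}\cdots Z_k$ has positive entries.
\item[(Z3)] There are $\lambda>0$ and a basis $w_1,\ldots,w_d$ of $\bR^d$ with $|Q_kw_i|=e^{\nu_i\lambda k+o(k)}$, where
\[
1=\nu_1>\cdots>\nu_g>0\ge\nu_{g+1}\ge\cdots\ge\nu_d,\qquad\textstyle\sum_i\nu_i=0.
\]
No nonzero $h\in\cH$ satisfies $|Q_kh|=e^{o(k)}$.
\end{itemize}
Indeed, the induction has a finite ergodic invariant measure equivalent to Lebesgue measure, for which $\log\|Z_0\|$ is integrable \cite{Zo96}. The ergodic theorem gives (Z1). Applied to a set of positive measure on which $Q_p$ is positive for a fixed $p$, it gives (Z2). Property (Z3) is Oseledets' theorem, together with the theorems of Forni \cite{Fo02} and Avila and Viana \cite{AV} that the exponents on $\cH$ are nonzero and simple.

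We assume all of this from now on. Note that (Z1) gives $\|Z_k\|=e^{o(k)}$ and $\|Z_{k'-1}\cdots Z_k\|=e^{o(k)}$. The next two lemmas are standard, and we include the proofs.

\begin{lemma}\label{l:towers}
(i) The towers of level $k$ have heights $e^{\lambda k+o(k)}$, and $|I_j^{(k)}|=e^{-\lambda k+o(k)}$.

(ii) \cite{Zo97} Every orbit segment is a concatenation of passages, at most $2\|Z_k\|$ of which have level $k$.

(iii) There are integers $k(n)\sim\lambda^{-1}\log n$ such that every orbit segment of length $n$ contains a passage through each tower of level $k(n)$. In particular, it meets every interval of length $\kappa_n$, for some $\kappa_n=n^{-1+o(1)}$.
\end{lemma}
\begin{proof}
The largest height of level $k$ is comparable to $\|Q_k\|=e^{\lambda k+o(k)}$. By (Z2), every height of level at least $k'$ is at least this large, which gives the first claim. Also by (Z2), the ratios of the lengths of level $k$ are at most $\|Z_{k'-1}\cdots Z_k\|$. Since the towers partition $I$, (i) follows.

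For (ii), cut the segment at its visits to the smallest $I^{(k)}$ which it meets. Then cut the two end pieces at their visits to $I^{(k-1)}$, and so on. For (iii), a segment twice as long as the largest height of level $k'$ contains a passage of level $k'$, and therefore visits every floor of level $k$.
\end{proof}

\begin{lemma}\label{l:shadow}
Let $b\in\bR$, and let $m_k=\sum_ic_i(k)\,Q_kw_i$ satisfy $|m_{k+1}-Z_km_k|\le e^{b\lambda k+o(k)}$. Then $h_i:=\lim_kc_i(k)$ exists whenever $\nu_i>b$, and $h:=\sum_{\nu_i>b}h_iw_i$ satisfies $|m_k-Q_kh|\le e^{b\lambda k+o(k)}$. Moreover, any nonzero $h=\sum h_iw_i$ has $|Q_kh|=e^{\nu\lambda k+o(k)}$, where $\nu=\max\{\nu_i:h_i\ne0\}$.
\end{lemma}
\begin{proof}
Since $\det Q_k=\pm1$ and $\sum\nu_i=0$, Cramer's rule bounds the $i$th coordinate of a vector $y$ in the basis $(Q_kw_j)_j$ by $|y|\,e^{-\nu_i\lambda k+o(k)}$. This implies the last assertion. It also gives
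\begin{equation}\label{e:incr}
|c_i(k+1)-c_i(k)|\le|m_{k+1}-Z_km_k|\,e^{-\nu_i\lambda k+o(k)}.
\end{equation}
Sum these bounds from $k$ to $\infty$ if $\nu_i>b$, and from $0$ to $k-1$ otherwise.
\end{proof}

We will also use the following form of the Gottschalk--Hedlund theorem.

\begin{proposition}\cite[\S3]{MMY12}\label{p:gh}
Suppose $T$ has no connection, and $\varphi$ extends continuously to each $\overline{I_j}$. If the Birkhoff sums of $\varphi$ are bounded, then $\varphi=v\circ T-v$ for some $v\in C^0(\overline I)$.
\end{proposition}

\section{Proof of Theorems \ref{t:spec}, \ref{t:delta}, \ref{t:dev} and \ref{t:cont}}\label{s:pf}

\subsection{The transversal and the null set $\cN$}\label{ss:transv}
Some orbit in $M'$ converges to $\Sigma$ in forward time. Otherwise the return map to a closed transversal in $M'$ would be defined everywhere, and the return arcs would sweep out an open and closed subset of $M$ missing $\Sigma$.

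This orbit is dense in backward time. Hence a long enough forward half of it meets a given transversal arc in $M'$ in a finite set of at least two points. Let $I$ be the open arc between two adjacent ones, parametrized so that $\eta=dx$. The forward orbits of its endpoints converge to $\Sigma$ without meeting $I$.

A point of $I$ which never returns to $I$ converges to $\Sigma$, so there are finitely many such points. They cut $I$ into intervals $I_1,\ldots,I_d$. A returning orbit arc cannot contain an endpoint of $I$. So the return time $\tau$ is smooth on each $I_j$, and the return map $T$ is a translation there. Thus $T$ is an interval exchange, which is irreducible because it has dense orbits. The return arcs fill $M'$ up to measure zero, and the area measure is $dx\,dt$. Therefore
\[
\varphi_f(x):=\int_0^{\tau(x)}f(\phi_tx)\,dt\qquad\text{satisfies}\qquad\int_I\varphi_f\,dx=\int_{M'}f\omega.
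\]

Let $\gamma_i$ be the loop formed by the return arc of a point of $I_i$ and a subarc of $I$. As is well known, these loops generate $H_1(M';\bR)$, and $(\gamma_i\cdot\gamma_j)$ is, up to sign, the antisymmetric matrix of the permutation \cite{Yo}. In particular, the two meanings of $g$ agree.

Push $\overline{I_j}$ slightly forward along the flow, and prolong both of its ends along their forward orbits to $\Sigma$. This gives a class $\beta_j\in H_1(M,\Sigma;\bZ)$ with $\int_{\beta_j}\eta=|I_j|$. The prolongations meet neither $I$ nor any return arc. So, for the appropriate orientation,
\begin{equation}\label{e:dual}
\gamma_i\cdot\beta_j=\delta_{ij}.
\end{equation}
Hence the $\beta_j$ are linearly independent, and evaluation on them is a surjection $H^1(M,\Sigma;\bR)\to\bR^d$.

For each irreducible permutation and each independent $d$-tuple of integral classes, take the preimage of the null set of lengths excluded in \S\ref{s:rec}. We define $\cN$ to be the union of these countably many null sets. For a typical flow, $T$ then has all the properties listed in \S\ref{s:rec}.

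\subsection{Integrals over a sector}
Let $\chi\ge0$ be a smooth cutoff equal to $1$ near $\sigma$, with sufficiently small support. Let $B_r$ be the disc of radius $r$ about $\sigma$. For a sector $S\subseteq M'$ at $\sigma$, put $F_S(s):=\int_{S_s}\chi f\,dt$.

\begin{lemma}\label{l:local}
(i) If $0<\alpha<\min(1,\alpha(f))$, then $\int_{S_s}\chi|f|\,dt+s|F_S'(s)|\le Cs^{\alpha-1}$.

(ii) If $\alpha(f)>1$, there is $\eps\in(0,1)$ such that $|F_S'(s)|+s|F_S''(s)|\le Cs^{\eps-1}$. Moreover, $\int_{S_s\cap B_r}|f|\,dt\to0$ as $r\to0$, uniformly in $s\ge0$.

(iii) If $\alpha(f)<\infty$, there are a sector $S\subseteq M'$ and subarcs of $S_s$, shrinking to the fixed point as $s\to0$, over which $|\int f\,dt|\ge cs^{\alpha(f)-1}$ with $c>0$.
\end{lemma}
\begin{proof}
Cover $\pi^{-1}(\sigma)$ by finitely many coordinate boxes, with $|\xi|,|\zeta|<1$, in which $H_\sigma=\pm\xi^N\zeta^{N'}$ and $\{\xi=0\}$ lies in an exceptional curve $E$. There are three types of box:
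\begin{itemize}
\item[(a)] $\{\zeta=0\}$ lies in another exceptional curve $E'$;
\item[(b)] $N'=0$;
\item[(c)] $\{\zeta=0\}$ lies in the strict transform of a real branch. Here $N'=1$, since the critical point is isolated.
\end{itemize}
By Taylor's formula for $f$,
\[
\pi^*(f\omega)=G(\xi,\zeta)\,\xi^p\zeta^{p'}\,\frac{d\xi}\xi\wedge\frac{d\zeta}\zeta
\]
with $G$ smooth. Here $p=v_E(f)+A_E$, while $p'=v_{E'}(f)+A_{E'}$ in type (a) and $p'=1$ otherwise. An infinite order is replaced by any large integer.

For (i) and (ii), we use $\chi$ and a partition of unity to make $G$ compactly supported. Up to the axes, $\pi^{-1}(S)$ meets a box in a union of quadrants. If this union is nonempty, the exceptional axes border $M'$. Up to sign, the quadrant $\xi,\zeta>0$ contributes
\begin{equation}\label{e:quad}
\frac1{Ns}\int G\,\xi^p\zeta^{p'}\,\frac{d\zeta}\zeta,\qquad\xi=(s\zeta^{-N'})^{1/N},
\end{equation}
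to $F_S(s)$, and the others are similar. Suppose that
\begin{equation}\label{e:cond}
p>\alpha N\quad\text{and}\quad p'>\alpha N'.
\end{equation}
Then $\xi^p\zeta^{p'}\le s^\alpha\zeta^{p'-\alpha N'}$. So \eqref{e:quad} is $O(s^{\alpha-1})$, even with $|G|$ in place of $G$. Applying $s\partial_s$ to \eqref{e:quad} replaces $G$ by $\frac1N(\xi\partial_\xi+p-N)G$, so the same bound holds after any number of applications. Under the hypothesis of (i), condition \eqref{e:cond} holds in all three types. This proves (i).

For (ii), take $\alpha=1+\eps<\min(2,\alpha(f))$. Then \eqref{e:cond} still holds in types (a) and (b). In type (c), rewrite \eqref{e:quad} as
\begin{equation}\label{e:typec}
\int G(\xi,s\xi^{-N})\,\xi^{p-N}\,\frac{d\xi}\xi .
\end{equation}
Now $s\partial_s$ replaces $G$ by $\zeta\partial_\zeta G$. This raises $p'$ to $2$, after which \eqref{e:cond} holds. The bounds on the derivatives follow.

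If $S_s$ meets $B_r$, then $s\le Cr$. So types (a) and (b) contribute $O(r^\eps)$ to $\int_{S_s\cap B_r}|f|\,dt$. In type (c), $\xi$ tends to zero uniformly on $\pi^{-1}(B_r)\cap\operatorname{supp}G$ as $r\to0$. Since $p>N$, formula \eqref{e:typec} completes the proof of (ii).

For (iii), take $E$ attaining the minimum in the definition of $\alpha(f)$. Near a general point of an arc of $E$ bordering $M'$, there is a box of type (b) on which $G\ne0$, and whose half $\xi>0$ maps into a sector $S\subseteq M'$. By \eqref{e:quad}, the arcs $\xi=s^{1/N}$, $0\le\zeta\le\zeta_0$ have the required property.
\end{proof}

\subsection{The return integral}\label{ss:return}
Let $e$ be an endpoint of some $I_j$, and let $x\in I_j$ be at a small distance $s$ from $e$. The orbit of $x$ follows that of $e$ toward $\Sigma$. If it has not yet returned to $I$, it crosses a sector $S$ along $S_s$ and leaves along an outgoing half-branch. If this belongs to a saddle connection, the orbit crosses another sector at the same level $s$, and so on.

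No sector is repeated. Indeed, each sector in the chain determines the preceding one, and the first is entered along an orbit which is not a saddle connection. So the chain ends with an outgoing orbit which is dense in $M'$, and hence meets $I$. Taking the discs $U_\sigma$ small, we get
\[
\varphi_f(x)=(\text{a function smooth up to }s=0)+\sum_{S\text{ in the chain}}F_S(s).
\]
Every sector $S\subseteq M'$ occurs in one of these chains. This is because almost all arcs $S_s$ lie on return arcs, and a return arc which comes close to $\Sigma$ starts close to an endpoint.

Let $\rho(x)$ be the distance from $x$ to the nearest endpoint of an $I_j$. By Lemma \ref{l:local},
\begin{align}
\varphi_{|f|}+\rho|\varphi_f'|&\le C\rho^{-a}&&\text{for each }a\in(a(f),1),\label{e:phi1}\\
|\varphi_f'|+\rho|\varphi_f''|&\le C\rho^{\eps-1}&&\text{for some }\eps\in(0,1),\text{ if }\alpha(f)>1.\label{e:phi2}
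\end{align}

\subsection{The distributions $D_i$}\label{ss:dist}
For $\varphi\in L^1(I)$ and $x\in I^{(k)}$, let $R_k\varphi(x)$ be the sum of $\varphi$ over the passage of level $k$ starting at $x$. Let $m_k(\varphi)\in\bR^d$ be the vector of the averages of $R_k\varphi$ over the intervals $I_j^{(k)}$. For a step function $h\in\bR^d$ we have $m_k(h)=Q_kh$. Put $\ell_k:=\frac12\min_j|I_j^{(k)}|$, which is nonincreasing in $k$.

For $\varphi$ continuous on each $I_j$ and $\delta\le\ell_0$, define the truncation $\varphi_\delta$ as follows. It is continuous on each $I_j$, equals $\varphi$ where $\rho\ge\delta$, and is locally constant elsewhere.

\begin{lemma}\label{l:trunc}
Suppose that $\varphi$ is $C^1$ on each $I_j$ and $|\varphi'|\le C\rho^{-1-a}$, with $0<a<1$. Then there is $C'$ such that, for all $k$ and $0<\delta\le\ell_k$,
\[
\|\varphi-\varphi_\delta\|_{L^1}\le C'\delta^{1-a},\qquad|R_k\varphi_\delta-m_k(\varphi)_j|\le C'\delta^{-a}\ \text{ on }I_j^{(k)}.
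\]
Consequently, $|m_{k+1}(\varphi)-Z_km_k(\varphi)|\le e^{a\lambda k+o(k)}$.
\end{lemma}
\begin{proof}
The first bound holds because $\varphi=O(\rho^{-a})$. The total variation of $\varphi_\delta$ on the intervals $I_i$ is $O(\delta^{-a})$. Since the floors of a tower are disjoint, this also bounds the oscillation of $R_k\varphi_\delta$ on $I_j^{(k)}$. The averages of $R_k\varphi$ and $R_k\varphi_\delta$ differ by at most $\|\varphi-\varphi_\delta\|_{L^1}/\ell_k=O(\delta^{-a})$. This gives the second bound.

For the last assertion take $\delta=\ell_{k+1}$. A value of $R_{k+1}\varphi_\delta$ on $I_i^{(k+1)}$ is a sum of values of $R_k\varphi_\delta$, of which $(Z_k)_{ij}$ are taken on $I_j^{(k)}$. So the difference is $O(\|Z_k\|\ell_{k+1}^{-a})$.
\end{proof}

Thus Lemma \ref{l:shadow} applies to $m_k(\varphi)$ with $b=a$. It defines numbers $h_i(\varphi)=\lim_kc_i(k)$ for $\nu_i>a$, which do not depend on $a$.

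For any $\varphi$ we have $\int_I\varphi=\sum_j|I_j^{(k)}|\,m_k(\varphi)_j$. Taking $\varphi=w_i$ and $k\to\infty$ shows that $\int_Iw_i=0$ for $i>1$. We normalize $\int_Iw_1=1$, and then $h_1(\varphi)=\int_I\varphi$.

For $i\le g$, let $V_i:=\{f:a(f)<\nu_i\}$. This subspace is defined by finitely many linear conditions on the jets at $\Sigma$, and $V_1=C^\infty(M)$. By \eqref{e:phi1} we can set
\[
D_i(f):=h_i(\varphi_f),\qquad f\in V_i.
\]
Each $c_i(k)$ is continuous on $L^1(I)$, so $D_i$ is continuous by the Banach--Steinhaus theorem. Extend it linearly to $C^\infty(M)$ in any way. The choice does not affect the right side of \eqref{e:dev}, since $a(f)\ge\nu_i$ outside $V_i$.

To prove independence, fix $j\le g$. Approximate $w_j$ in $L^1$ by smooth functions $\psi_n$, compactly supported in $I_1\cup\cdots\cup I_d$ and of uniformly bounded variation. Each $\psi_n$ is $\varphi_f$ for some $f\in C_c^\infty(M')$. The proof of Lemma \ref{l:trunc} gives $|m_{k+1}(\psi_n)-Z_km_k(\psi_n)|\le C\|Z_k\|$, uniformly in $n$. By \eqref{e:incr}, the limits defining $h_i(\psi_n)$ for $i\le g$ are uniform in $n$. Hence $h_i(\psi_n)\to\delta_{ij}$, and the $D_i$ are independent on $C_c^\infty(M')$.

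\subsection{Proof of Theorem \ref{t:dev}}
It suffices to treat almost every $x\in I$. Let $t_n$ be the time of the $n$th return of $x$. By the ergodic theorem and the Borel--Cantelli lemma, for almost every $x$ the ratio $t_n/n$ has a finite positive limit, and
\[
\min_{i\le n}\rho(T^ix)\ge n^{-1-o(1)}.
\]
Fix such an $x$; the choice does not involve $f$. Let $\nu$ be the right side of \eqref{e:dev}. Since $\cI_f(x,t)$ is monotone in $t$, we must show that $\cI_f(x,t_n)=n^{\nu+o(1)}$.

Take $a>a(f)$ so close to $a(f)$ that no $\nu_i$ lies in $(a(f),a]$. Write $m_k=m_k(\varphi_f)$. By Lemmas \ref{l:shadow} and \ref{l:trunc},
\begin{equation}\label{e:mk}
|m_k|\le e^{\max(\nu,a)\lambda k+o(k)},\qquad\text{and}\quad|m_k|=e^{\nu\lambda k+o(k)}\ \text{ if }\nu>a(f).
\end{equation}
Let $K\sim\lambda^{-1}\log n$ be the largest level which has a tower of height at most $n$. Put
\[
\delta:=\min\bigl(\ell_K,\ \min_{i\le n}\rho(T^ix)\bigr)\ge n^{-1-o(1)}.
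\]
Along $x,\ldots,T^nx$, the function $\varphi_f$ agrees with its truncation at $\delta$. By Lemma \ref{l:trunc}, its sum over any passage in this segment through the $j$th tower of level $k$ is therefore
\begin{equation}\label{e:pass}
(m_k)_j+O(\delta^{-a}).
\end{equation}

\emph{Upper bound.} The integral of $f$ up to a time $t\le t_n$ is a Birkhoff sum of $\varphi_f$ plus an integral over part of one return arc. The latter is $O(\delta^{-a})$ by \eqref{e:phi1}. By Lemma \ref{l:towers}(ii), \eqref{e:mk} and \eqref{e:pass},
\[
\cI_f(x,t_n)\le C\sum_{k\le K}\|Z_k\|\,(|m_k|+\delta^{-a})\le n^{\max(\nu,a)+o(1)}.
\]
Now let $a$ decrease to $a(f)$.

\emph{Lower bound.} There is nothing to prove if $\nu=0$. Otherwise it is enough to find a subarc of the orbit, before time $t_n$, over which $|\int f\,dt|\ge n^{\nu-o(1)}$.

If $\nu>a(f)$, then $\nu>a$. By Lemma \ref{l:towers}(iii), the segment contains a passage through each tower of level $k(n)$. By \eqref{e:mk} and \eqref{e:pass}, one of these gives the subarc.

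If $\nu=a(f)>0$, let $S$ be the sector of Lemma \ref{l:local}(iii). By \S\ref{ss:return}, it occurs in the chain of an endpoint $e$ of some $I_j$. By Lemma \ref{l:towers}(iii), the segment visits $I_j$ at a distance $s\le\kappa_n$ from $e$. The next return arc contains $S_s$, and so has a subarc over which $|\int f\,dt|\ge cs^{-a(f)}\ge n^{\nu-o(1)}$.

This proves \eqref{e:dev}. Finally, if $f=Xu$ with $u$ smooth, then $\cI_f$ is bounded, and \eqref{e:dev} forces $D_i(f)=0$. So the $D_i$ are invariant.\qed

\subsection{Proof of Theorem \ref{t:cont}}\label{ss:cont}
From now on the flow is minimal, so $M'=M\setminus\Sigma$. We need two lemmas.

\begin{lemma}\label{l:cob}
Suppose that $\varphi$ is $C^2$ on each $I_j$, that $|\varphi'|+\rho|\varphi''|\le C\rho^{\eps-1}$ with $0<\eps<1$, and that $\int_I\varphi'=0$. Then $\varphi=h+v\circ T-v$, where $v\in C^0(\overline I)$, $h=\sum_{\nu_i\ge0}h_iw_i$, and $h_i=h_i(\varphi)$ for $i\le g$.
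\end{lemma}
\begin{proof}
Lemma \ref{l:trunc} applies to $\varphi'$ with $a=1-\eps$, and $h_1(\varphi')=0$. Hence $|m_k(\varphi')|\le e^{\theta\lambda k+o(k)}$, where $\theta:=\max(a,\nu_2)<1$. Since $(R_k\varphi)'=R_k(\varphi')$, the same lemma with $\delta=\ell_k$ bounds the oscillation of $R_k\varphi$ on $I_j^{(k)}$ by
\[
\int_{I_j^{(k)}}|R_k(\varphi')|\le|I_j^{(k)}|\,\bigl(|m_k(\varphi')|+C\ell_k^{-a}\bigr)+C\ell_k^{1-a}\le e^{(\theta-1)\lambda k+o(k)}.
\]
A bound of the same form follows for $|m_{k+1}(\varphi)-Z_km_k(\varphi)|$.

Apply Lemma \ref{l:shadow} with a number $b<0$ larger than $\theta-1$ and than all negative $\nu_i$. We obtain $h$ of the stated form with $\sup|R_k(\varphi-h)|\le e^{b\lambda k+o(k)}$. By Lemma \ref{l:towers}(ii), the Birkhoff sums of $\varphi-h$ are bounded. As $\varphi'$ is integrable, Proposition \ref{p:gh} applies.
\end{proof}

\begin{lemma}\label{l:ext}
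Suppose that $\alpha(f)>1$. Then every continuous solution of $Xu=f$ on $M\setminus\Sigma$ extends continuously to $M$.
\end{lemma}
\begin{proof}
Let $S$ be a sector at $\sigma$, and let $\eps>0$. By Lemma \ref{l:local}(ii), there is a small $r$ such that $\int_{S_s\cap B_r}|f|\,dt<\eps$ for all $s$. Let $y$ be the point where the incoming half-branch of $S$ enters $B_r$. For small $s>0$, the set $S_s\cap B_r$ is one orbit arc starting close to $y$. Hence $|u-u(y)|\le2\eps$ at all points of $\overline S\setminus\{\sigma\}$ close enough to $\sigma$. So $u$ has a limit at $\sigma$ within $\overline S$. Adjacent sectors share a half-branch, so these limits agree.
\end{proof}

Suppose first that $Xu=f$ with $u\in C^0(M)$. Then $\cI_f$ is bounded, so $D_i(f)=0$ by Theorem \ref{t:dev}. The integrals of $f$ over arcs shrinking to a point tend to zero, so $\alpha(f)>1$ by Lemma \ref{l:local}(iii).

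Conversely, assume these conditions. Let $W_\sigma$ be the union of the nonconstant orbits which converge to $\sigma$ in one direction. These sets are disjoint, since there are no saddle connections. For $y\in W_\sigma$, let $P(y)$ be the signed integral of $f\,dt$ along the orbit from $\sigma$ to $y$. It converges by Lemma \ref{l:local}(ii).

At an endpoint $e$ of $I_j$, we interpret values of functions and of $T$ as limits from within $I_j$. By \S\ref{ss:return}, the points $e$ and $Te$ lie in the same $W_\sigma$. By Lemma \ref{l:local}(ii), $\varphi_f(e)=P(Te)-P(e)$. Define
\[
\partial_\sigma\varphi:=\sum_j\ \sum_{e\in\partial I_j\cap W_\sigma}\pm\varphi(e),
\]
with the sign $+$ at right endpoints and $-$ at left ones.

If $\varphi(e)=v(Te)-v(e)$ at all endpoints, for any function $v$, then $\partial_\sigma\varphi=0$. To see this, sum the increments of $v\cdot1_{W_\sigma}$ over the intervals $TI_j$ and over the intervals $I_j$. Both sums telescope to its increment over $I$.

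In particular $\partial_\sigma\varphi_f=0$, and summing over $\sigma$ gives $\int_I\varphi_f'=0$. By \eqref{e:phi2} and Lemma \ref{l:cob}, $\varphi_f=h+v\circ T-v$. As $D_i(f)=0$, the vector $h$ lies in the span of the $w_i$ with $\nu_i=0$. Also $\partial_\sigma h=0$ for all $\sigma$. This says that $\beta:=\sum_jh|_{I_j}\,\beta_j$ has no boundary, so it comes from $H_1(M;\bR)$, which is spanned by the $\gamma_j$. By \eqref{e:dual}, $h=(\gamma_i\cdot\beta)_i\in\cH$. Now (Z3) and the last assertion of Lemma \ref{l:shadow} give $h=0$.

Thus $\varphi_f=v\circ T-v$. Every nonconstant orbit meets $I$, and so
\begin{equation}\label{e:u}
u(\phi_tx):=v(x)+\int_0^tf(\phi_rx)\,dr,\qquad x\in I,\ t\in\bR,
\end{equation}
is a well-defined solution on $M\setminus\Sigma$. It is continuous because $(x,t)\mapsto\phi_tx$ is a local diffeomorphism. By Lemma \ref{l:ext}, it extends to $M$.\qed

\subsection{Proof of Theorems \ref{t:spec} and \ref{t:delta}}
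If $\sigma$ is totally real, then all infinitely near points of the curve $H_\sigma=0$ are real. So we may take $\pi$ to be the real locus of an embedded resolution of the complex curve. Every exceptional curve of that resolution has a circle of real points, which borders $M'=M\setminus\Sigma$. For $0\le\alpha\le1$, consider the ideal of complex germs at $\sigma$
\[
\cJ_\sigma^\alpha:=\{f:v_E(f)+A_E>\alpha N_E\text{ for all }E\}.
\]
It has finite colength and is defined over $\bR$, so the same conditions cut out a subspace of smooth real germs of the same codimension.

For $\alpha<1$, it is the multiplier ideal of $H_\sigma$ with exponent $\alpha$. By a theorem of Varchenko (see \cite{Bud}), for $0<\alpha<1$ and small $\eps>0$ the dimension of $\cJ_\sigma^{\alpha-\eps}/\cJ_\sigma^\alpha$ is the multiplicity of $\alpha$ in $\Sp(H_\sigma)$. For $\alpha=1$, it is the adjoint ideal, i.e., the preimage of the conductor of the curve \cite[\S9.3.E]{Laz}. This has colength $\delta_\sigma$.

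Now $\alpha(f)>\alpha$ if and only if the Taylor series of $f$ satisfies the conditions defining $\cJ_\sigma^\alpha$ for each $\sigma$. The $D_i$ are independent on functions vanishing near $\Sigma$. So their values and the jets of $f$ at $\Sigma$ can be prescribed independently, and the global and local codimensions add. Theorem \ref{t:spec} therefore follows from Theorem \ref{t:dev}, and Theorem \ref{t:delta} from Theorem \ref{t:cont}.\qed

\section{Proof of Theorem \ref{t:smooth}}\label{s:smooth}
Call a smooth function on $M$ \emph{flat} if its Taylor series at every point of $\Sigma$ is zero. Such a function has $\alpha(f)=\infty$. We reduce the theorem to flat functions, and for these to the corresponding statement about $T$. Write $\Delta v:=v\circ T-v$, and let $\widehat I$ be the disjoint union of the $\overline{I_j}$.

\subsection{The statement for $T$}
\begin{lemma}\label{l:closedT}
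The operator $\Delta:C^\infty(\overline I)\to C^\infty(\widehat I)$ has closed image.
\end{lemma}
\begin{proof}
Let $B\subseteq C^2(\widehat I)$ consist of the functions with uniformly bounded Birkhoff sums. It is a Banach space, normed by the $C^2$ norm plus the supremum of these sums. By Lemma \ref{l:cob}, it has finite codimension in $C^2(\widehat I)$. By the open mapping theorem, it is therefore closed, and its norm is equivalent to the $C^2$ norm.

Since $T$ has dense orbits, the supremum of the Birkhoff sums of $\Delta v$ is the oscillation of $v$. Also, $\Delta$ commutes with differentiation. So the oscillation of the $r$th derivative of $v$ is at most $C\|\Delta v\|_{C^{r+2}}$. For $v$ of mean zero this gives $\|v\|_{C^r}\le C_r\|\Delta v\|_{C^{r+2}}$ for all $r$, and the lemma follows.
\end{proof}

\subsection{Flat functions}
Choose a smooth vector field $Y$ on $M\setminus\Sigma$ with $\eta(Y)=1$. We take it tangent to $I$, and equal to $\nabla H_\sigma/|\nabla H_\sigma|^2$ in the analytic chart near each $\sigma$. Then $\eta([X,Y])=0$, so $[X,Y]=qX$ for a function $q$. Hence
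\begin{equation}\label{e:L}
Xu=f\quad\Longrightarrow\quad X(Yu)=Lf,\qquad\text{where }Lf:=Yf+qf.
\end{equation}
Write $|y|$ for the distance from $y$ to $\sigma$. By the \L ojasiewicz inequality, $|\nabla H_\sigma(y)|$ is bounded below by a power of $|y|$. So $Y$, $q$ and each of their derivatives grow at most like a power of $1/|y|$. Therefore $L$ preserves flat functions.

\begin{lemma}\label{l:flat}
The map $f\mapsto\varphi_f$ sends flat functions continuously into $C^\infty(\widehat I)$. If $f$ is flat and $\varphi_f=\Delta v$ with $v\in C^\infty(\overline I)$, then $Xu=f$ has a solution $u\in C^\infty(M)$.
\end{lemma}
\begin{proof}
Apply \eqref{e:L} to the solution along the return arcs which vanishes at their starting points. Since $Y=\partial_x$ on $I$, we get $\varphi_f'=\varphi_{Lf}$. By \eqref{e:phi2}, all derivatives of $\varphi_f$ are then bounded. Continuity follows from the closed graph theorem.

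For the second assertion, define $u$ by \eqref{e:u}. It is smooth on $M\setminus\Sigma$, and $X(Y^ku)=L^kf$. By Lemma \ref{l:ext}, each $Y^ku$ extends continuously to $M$. Fix $\sigma$, and write $H=H_\sigma$. By Borel's lemma, there is a smooth function $\Phi$ of one variable with $\Phi^{(k)}(0)=(Y^ku)(\sigma)$ for all $k$. Near $\sigma$ put $u_0:=u-\Phi(H)$. Then $Y^ku_0$ vanishes at $\sigma$, and $X(Y^ku_0)=L^kf$. We will show that $u_0$ extends smoothly, with zero Taylor series.

On a half-branch, $Y^ku_0$ is the integral of $\pm L^kf/|X|$ with respect to arc length from $\sigma$. So $Y^ku_0=O(|y|^n)$ on $H^{-1}(0)$, for all $n$.

Now let $y$ be any point near $\sigma$. By the \L ojasiewicz gradient inequality, the trajectory of $Y$ through $y$ converges at time $-H(y)$ to a point $y^*\in H^{-1}(0)$, possibly $\sigma$ itself. Its length is at most $C|H(y)|^\theta$, for a fixed $\theta\in(0,1)$. Thus $|y^*|\le C|y|^\theta$. Taylor's formula along this trajectory gives
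\[
Y^ju_0(y)=\sum_{k<n}\frac{H(y)^k}{k!}\,Y^{j+k}u_0(y^*)+O(|H(y)|^n).
\]
Hence $Y^ju_0=O(|y|^n)$ for all $j$ and $n$. The same holds for $X^iY^ju_0=X^{i-1}L^jf$ when $i\ge1$. Every partial derivative is a combination of the operators $X^iY^j$, with coefficients growing at most like a power of $1/|y|$. So all partial derivatives of $u_0$ tend to zero at $\sigma$. It follows that $u_0$, and hence $u$, is smooth there.
\end{proof}

\subsection{Reduction to flat functions}
Let $\widehat{\mathcal O}$ be the product of the rings of formal power series at the points of $\Sigma$, with the topology of coefficientwise convergence. The operator $X$ on $\widehat{\mathcal O}$ is the transpose of an operator on distributions supported on $\Sigma$. Its image is the annihilator of the kernel of that operator, so $X\widehat{\mathcal O}$ is closed. By Borel's lemma, the map $\Theta:C^\infty(M)\to X\widehat{\mathcal O}$ sending $u$ to the Taylor series of $Xu$ is a surjection of Fr\'echet spaces. Hence it is open.

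Suppose that $Xu_n\to f$ in $C^\infty(M)$. The Taylor series of $f$ lies in $X\widehat{\mathcal O}$, so after subtracting an element of $XC^\infty(M)$ we may assume that $f$ is flat. Then $\Theta(u_n)\to0$. Since $\Theta$ is open, there are $\tilde u_n\to0$ with $\Theta(\tilde u_n)=\Theta(u_n)$. Replacing $u_n$ by $u_n-\tilde u_n$, we may assume that each $Xu_n$ is flat.

By Lemma \ref{l:flat}, $\Delta(u_n|_{\overline I})=\varphi_{Xu_n}$ converges to $\varphi_f$ in $C^\infty(\widehat I)$. By Lemma \ref{l:closedT}, $\varphi_f=\Delta v$ with $v$ smooth. By Lemma \ref{l:flat} again, $f\in XC^\infty(M)$. So the image is closed, and the second formulation follows from the Hahn--Banach theorem.\qed

\end{document}
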